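\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rr}{\bar{\mathrm{r}}}
\newcommand{\di}{\operatorname{di}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

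\title{Intersections and joins in free groups:\\ the exact degree of inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The degree of inertia of a finitely generated non-cyclic subgroup $H$ of a free group $F$ is the least $\mu$ such that $\rk(H\cap G)-1\le\mu\,(\rk(G)-1)$ for all finitely generated non-cyclic $G<F$.
It is known to equal 1 for echelon subgroups and, more generally, exactly when $H$ is compressed.
We determine it for every $H$.
It is a computable fraction with numerator less than $\rk(H)$, given by the intersections of $H$ with the conjugates of a single compressed subgroup.
We also prove that
$\rk(H\cap G)+\rk(H\vee G)\le\rk(H)+\rk(G)+d(H)d(G)$,
where $d(H)$ is the largest drop in rank from $H$ to a subgroup containing it.
This settles Soroko's conjecture on the possible ranks of joins and intersections.
The proofs use linear algebra on finite graphs.
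\end{abstract}

\section{Introduction}
\label{sec1}
Let $H$ and $G$ be finitely generated subgroups of a free group $F$, and let $\rr(H)=\max(\rk(H)-1,0)$ be the reduced rank.
The Hanna Neumann Conjecture, in the strengthened form due to W.~Neumann~\cite{N90}, asserts that
\[
\rr(H,G):=\sum_{HgG\in H\backslash F/G}\rr(H\cap gGg^{-1})\;\le\;\rr(H)\,\rr(G).
\]
It was proved by Friedman~\cite{F15} and by Mineyev~\cite{M12}.

For particular subgroups $H$ much more is true.
Dicks and Ventura~\cite{DV96} called $H$ \emph{inert} if $\rk(H\cap G)\le\rk(G)$ for all $G$, and \emph{compressed} if this holds for all $G$ containing $H$.
Rosenmann~\cite{R13} proved that echelon subgroups are inert, and Abdenbi~\cite{A22} extended this to generalized echelon subgroups.
Antol\'in and Jaikin-Zapirain~\cite{AJ22} proved inertia for $L^2$-independent subgroups.
Finally, Jaikin-Zapirain~\cite{J24} showed that every compressed subgroup is inert, and even satisfies $\rr(H,G)\le\rr(G)$ for all $G$.

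The class of inert subgroups is therefore known, and what remains is to find the right inequality for an arbitrary subgroup.
Following Roy and Ventura~\cite{RV21}, the \emph{degree of inertia} of a non-cyclic $H$ is
\[
\di(H)=\sup_G\frac{\rr(H\cap G)}{\rr(G)},
\]
where $G$ ranges over the finitely generated non-cyclic subgroups.
Ivanov~\cite{I18a} showed by linear programming that the related ratio $\rr(H,G)/\rr(G)$ has a computable maximum, attained at a subgroup whose graph has at most doubly exponential size.
He asked whether $\di(H)$ can be smaller than this maximum, and whether it is computable.
Roy and Ventura also asked whether the supremum defining $\di(H)$ is always attained.

Our main result is Theorem~\ref{main} in Section~\ref{sec4}.
For every non-cyclic $H$ it gives a \emph{compressed} subgroup $C$, of at most singly exponential size, such that
\[
\di(H)=\max_G\frac{\rr(H,G)}{\rr(G)}=\frac{\rr(H,C)}{\rr(C)}.
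\]
The last numerator is at most $\rr(H)$, and it exceeds the denominator by at most the \emph{defect}
$d(H)=\rk(H)-\min\{\rk(L):H<L<F\}$.
In particular,
\[
\rr(H,G)\le(1+d(H))\,\rr(G).
\]
The inertia theorems above are the case $d(H)=0$ of this inequality.
The strengthened Hanna Neumann inequality follows from it because $1+d(H)\le\rr(H)$.

In Section~\ref{sec5} we bring in the join $H\vee G=\langle H,G\rangle$ and show that the rank is submodular up to the error $d(H)d(G)$ (Theorem~\ref{join}).
Earlier bounds involving the join are due to Kent~\cite{K09} and to Ivanov~\cite{I18b}.
The latter reads $\rr(H\cap G)\le i(i-1)/2$, where $i=\rk(H)+\rk(G)-\rk(H\vee G)$.
Soroko~\cite{So20} conjectured the complete list of possible ranks of $H$, $G$, $H\vee G$ and $H\cap G$, and proved his conjecture for $\rk(H)=2$.
We prove it in full (Theorem~\ref{soroko}).
We also answer a question of Ivanov~\cite{I17} on equality in the Hanna Neumann inequality.

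Section~\ref{sec6} returns to the echelon form.
There we extend Rosenmann's theorem, with the best constant, to echelon forms with steps of any height, and we show that the supremum defining $\di(H)$ need not be attained.
Section~\ref{sec7} lists some open problems.

The tools are developed in Sections~\ref{sec2} and~\ref{sec3}.
Sheaves on graphs, their maximum excess and its behaviour under coverings are due to Friedman~\cite{F15}.
Tensor products of modules were used to bound intersections by Jaikin-Zapirain~\cite{J17}.
The use of the kernel of the augmentation comes from \cite{AJ22,J24}, and the field of two elements is already essential in~\cite{J24}.
For recent work on the case where the intersections have finite index in one of the subgroups, see Shomroni~\cite{Sh26} and the theorem of Jaikin-Zapirain presented in an appendix there.
We prove all the facts about sheaves that we need.

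\section{Sheaves on graphs}
\label{sec2}
Throughout, $F=F_n=\langle x_1,\ldots,x_n\rangle$ is free of rank $n\ge2$, the letters $H$ and $G$ denote finitely generated subgroups, and the sign $<$ between groups allows equality.
A subgroup $H$ is \emph{strictly compressed} if every subgroup that properly contains it has larger rank.

Graphs are finite and possibly disconnected.
Each edge $e$ is oriented, from $\iota e$ to $\tau e$, and paths may cross it in either direction.
A \emph{cell} is a vertex or an edge.
We put $\ex(X)=|E(X)|-|V(X)|$, and we let $\rr(X)$ be the sum of $\max(\ex(X_0),0)$ over the components $X_0$ of $X$.
A graph is \emph{branched} if all degrees are at least 2 and every component has a vertex of degree at least 3.

A \emph{graph over} $B$ is a graph with an immersion (a locally injective map) to $B$.
Maps between such graphs commute with the immersions, and $X\times Y$ denotes the fibre product over $B$.
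Let $R$ be the rose with edges $x_1,\ldots,x_n$.
A connected graph over $R$ with a base vertex represents a subgroup of $F$.
The conjugacy class of $H\neq1$ is represented by its \emph{core graph} $\Gamma(H)$, which has no vertices of degree 1.
If $X$ and $Y$ represent conjugates of $H$ and $G$, then the components of $X\times Y$ that are not trees represent, up to conjugacy, the non-trivial groups $H\cap gGg^{-1}$, one for each double coset (see \cite{St83,N90}).
Hence $\rr(H,G)=\rr(X\times Y)$.

All vector spaces are finite dimensional over the field $\FF$ with two elements.

\begin{defn}[Sheaf]
A \emph{sheaf} $\cN$ on a graph $B$ consists of a vector space $\cN_c$ for each cell $c$, called a stalk, and linear maps $\iota:\cN_e\to\cN_{\iota e}$ and $\tau:\cN_e\to\cN_{\tau e}$ for each edge $e$.
It is \emph{monic} if these maps are injective.
It is a \emph{local system} if it is monic and all its stalks have the same dimension.
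\end{defn}

Morphisms are families of linear maps commuting with $\iota$ and $\tau$.
Subsheaves, quotients, direct sums and tensor products are formed stalk by stalk, so tensoring is exact.
The sheaf $\one$ has all stalks $\FF$ and identity maps.
A graph $X$ over $B$ gives a monic sheaf $\FF[X]$, whose stalk at $c$ has as basis the cells of $X$ over $c$.
Note that $\FF[X]\otimes\FF[Y]=\FF[X\times Y]$.

\begin{defn}[Excess]
The \emph{excess} and the \emph{maximum excess} of $\cN$ are
\[
\ex(\cN)=\sum_{e\in E(B)}\dim\cN_e-\sum_{v\in V(B)}\dim\cN_v,
\qquad
\beta(\cN)=\max_{\cS\subseteq\cN}\ex(\cS).
\]
We call $\cN$ \emph{dense} if all its quotients have non-negative excess, \emph{strictly dense} if all its non-zero quotients have positive excess, and \emph{thin} if all its non-zero subsheaves have negative excess.
\end{defn}

Thus $\cN$ is dense if and only if $\beta(\cN)=\ex(\cN)$.
A \emph{regular cover} $\pi:B'\to B$ is the quotient map of a free action of a finite group $D$ on a graph $B'$.
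The pullback $\pi^*\cN$ has stalk $\cN_{\pi c}$ at $c$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] If $\cS\subseteq\cN$ then $\beta(\cS)\le\beta(\cN)\le\beta(\cS)+\beta(\cN/\cS)$. Moreover, $\beta$ is additive on direct sums.
\item[(b)] Among the subsheaves of $\cN$ of excess $\beta(\cN)$ there is a smallest one $\cN^-$ and a largest one $\cN^+$. The sheaf $\cN^-$ is strictly dense and $\beta(\cN/\cN^-)=0$. The sheaf $\cN^+$ is dense and $\cN/\cN^+$ is thin.
\item[(c)] Density and strict density pass to quotients and extensions, and thinness passes to subsheaves and extensions. Every morphism from a dense sheaf to a thin sheaf is zero. Thin sheaves are monic.
\item[(d)] For a regular cover $\pi$ with group $D$ we have $\beta(\pi^*\cN)=|D|\,\beta(\cN)$. The sheaf $\pi^*\cN$ is dense, strictly dense or thin if and only if $\cN$ is.
\end{enumerate}
\end{lemma}
\begin{proof}
Excess is additive in short exact sequences.
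Splitting a subsheaf of $\cN$ into its intersection with $\cS$ and its image in $\cN/\cS$ gives (a).
The same splitting, applied to subsheaves or to quotients, gives the first sentence of (c).
The image of a dense sheaf in a thin sheaf has non-negative excess, so it is zero.
If $0\ne u\in\cN_e$ is killed by $\iota$ or by $\tau$, then $u$, $\iota u$ and $\tau u$ span a subsheaf of non-negative excess, so $\cN$ is not thin.

Since $\ex(\cS+\cS')+\ex(\cS\cap\cS')=\ex(\cS)+\ex(\cS')$, the subsheaves of excess $\beta(\cN)$ are closed under sums and intersections.
This gives $\cN^\pm$, and the rest of (b) follows from additivity.

For (d), the subsheaves $(\pi^*\cN)^\pm$ are $D$-invariant by uniqueness, so they are pullbacks of subsheaves of $\cN$.
As pulling back multiplies excess by $|D|$, they equal $\pi^*(\cN^\pm)$.
It remains to note that the three properties are equivalent to $\cN^+=\cN$, $\cN^-=\cN$ and $\cN^+=0$ respectively.
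\end{proof}

Every monic sheaf $\cL$ embeds in a local system, by a linear version of the completion of an immersion to a covering.
Take $V=\FF^m$ with $m$ large and embed each vertex stalk $\cL_v$ in $V$.
For each edge $e$ choose $g_e\in GL(V)$ with $g_e\iota=\tau$ on $\cL_e$.
Let $\cV_g$ have all stalks $V$, with the maps $\iota=\id$ and $\tau=g_e$ at $e$.
Identifying $\cL_e$ with $\iota\cL_e$, we get $\cL\subseteq\cV_g$.

Every local system $\cV$ with stalks of dimension $m$ pulls back to $\one^m$ on some regular cover.
Indeed, take as cells over $c$ the ordered bases of $\cV_c$, with $D=GL_m(\FF)$.

\begin{lemma}\label{tensor}
Let $\cM$ be monic.
If $\cA$ is thin then so is $\cM\otimes\cA$, and if $\beta(\cA)=0$ then $\beta(\cM\otimes\cA)=0$.
If $\cM$ is a local system and $\cA$ is strictly dense then $\cM\otimes\cA$ is strictly dense.
\end{lemma}
\begin{proof}
On a suitable regular cover $\pi^*\cM\subseteq\one^m$, so $\pi^*(\cM\otimes\cA)\subseteq(\pi^*\cA)^m$.
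For a local system we may take these inclusions to be equalities.
Now apply Lemma~\ref{basic}.
\end{proof}

\begin{lemma}\label{graph}
If $X$ is a graph over $B$ then $\beta(\FF[X])=\rr(X)$.
In particular, $\FF[X]$ is dense if no component of $X$ is a tree.
It is strictly dense if and only if $X$ is branched.
\end{lemma}
\begin{proof}
Let $X'$ be obtained from $X$ by deleting an isolated vertex, or a vertex of degree 1 with its edge.
Then $\beta(\FF[X]/\FF[X'])=0$.
So the deletion changes neither $\beta$ nor $\rr$, and $\FF[X]$ is not strictly dense.
We may therefore assume that all degrees are at least 2, so that $\rr(X)=\ex(X)$.

Order the vertices of $X$.
The \emph{leading vertex} of a non-zero vector in a vertex stalk is the largest vertex in its support.
A subspace of dimension $r$ has exactly $r$ leading vertices.
Let $\cS\subseteq\FF[X]$, and let $\Lambda$ be the set of leading vertices of its vertex stalks.
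Each leading vertex of $\iota\cS_e$ lies in $\Lambda$ and is the initial vertex of an edge over $e$, and similarly for $\tau\cS_e$.
Hence $2\sum_e\dim\cS_e\le\sum_{x\in\Lambda}\deg(x)$, and
\[
2\ex(\cS)\le\sum_{x\in\Lambda}(\deg(x)-2)\le2\ex(X).
\]
This proves the formula for $\beta$.

Suppose that $X$ is branched and $\ex(\cS)=\ex(X)$.
Then both inequalities are equalities, for every ordering.
The least vertex in the ordering is a leading vertex of a subspace if and only if it belongs to that subspace.
By making a given vertex $x$ the least one, the second equality shows that $x\in\cS$ whenever $\deg(x)\ge3$.
The first equality shows that if $x\in\cS$ then $\cS$ contains all edges at $x$, and hence all neighbours of $x$.
So $\cS=\FF[X]$, and $\FF[X]$ is strictly dense.
If $X$ is not branched, then a component that is a circle gives a non-zero quotient of excess 0.
\end{proof}

The next proof is a first moment count over random matrices, of the kind used by Ernst-West, Puder and Seidel~\cite{EPS24}.

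\begin{lemma}\label{generic}
Let $\cL$ be monic and let $\cS$ be strictly dense.
There is a local system $\cV\supseteq\cL$ such that every morphism $\cS\to\cV$ has its image in $\cL$.
\end{lemma}
\begin{proof}
In the construction of $\cV_g$, choose the $g_e$ independently and uniformly among the allowed elements.
The implied constants below do not depend on $m$.

A morphism $\cS\to\cV_g$ is the same as a family $f$ of linear maps $f_v:\cS_v\to V$ such that, with $f_e:=f_{\iota e}\iota$, we have $g_ef_e=f_{\tau e}\tau$ for every edge $e$.
For any family $f$ and any cell $c$, let $a_c$ be the rank of the induced map $\cS_c\to V/\cL_c$.
Call $f$ \emph{bad} if some $a_c$ is non-zero and $f$ is a morphism for at least one choice of $g$.
In that case the $a_c$ are the dimensions of the stalks of a non-zero quotient of $\cS$, so $\sum_ea_e\ge1+\sum_va_v$.

There are $O(1)$ possible tuples $(a_c)$.
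For each of them there are $O(2^{m\sum_va_v})$ families, since the image of $f_v$ lies in the span of $\cL_v$ and $a_v$ further vectors.
For a given family to be a morphism, $g_e$ must take prescribed values on $a_e$ vectors that are independent modulo $\iota\cL_e$.
The images of these vectors are uniformly distributed over $\prod_{0\le j<a_e}(2^m-2^{j+\dim\cL_e})$ tuples.
So a given family is a morphism with probability $O(2^{-m\sum_ea_e})$.
The expected number of bad families that are morphisms is therefore $O(2^{-m})$, and for large $m$ some $g$ has none.
\end{proof}

\begin{defn}[Closed sheaf]
An \emph{augmented sheaf} is a sheaf $\cN$ with a morphism $\eps:\cN\to\one$.
It is \emph{closed} if $\ker\eps$ is thin.
A morphism is \emph{augmented} if it commutes with the augmentations.
\end{defn}

A tensor product of augmented sheaves is augmented by $\eps\otimes\eps$.
We augment $\FF[X]$ by sending every cell to 1, and we denote the kernel by $\cA_X$.
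The diagonal $\Delta:\FF[X]\to\FF[X]\otimes\FF[X]$, given on cells by $x\mapsto x\otimes x$, is augmented.
The existence of such a map singles out the graphs among the dense closed sheaves.

\begin{lemma}\label{recog}
\begin{enumerate}
\item[(a)] Closed sheaves are monic, and tensor products of closed sheaves are closed. There is at most one augmented morphism from a dense augmented sheaf to a closed sheaf.
\item[(b)] If $\cN$ is dense and closed and there is an augmented morphism $\Delta:\cN\to\cN\otimes\cN$, then $\cN\cong\FF[Y]$, as an augmented sheaf, for a graph $Y$ over $B$.
\item[(c)] If $\FF[X]$ is dense and $\FF[Y]$ is closed, then every augmented morphism $\FF[X]\to\FF[Y]$ is induced by a map $X\to Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A closed sheaf is an extension of a subsheaf of $\one$ by a thin sheaf, and both are monic.
If $(\cN,\eps)$ and $(\cN',\eps')$ are closed, then the exact sequence
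\[
0\to\cN\otimes\ker\eps'\to\ker(\eps\otimes\eps')\to\ker\eps
\]
and Lemma~\ref{tensor} show that $\ker(\eps\otimes\eps')$ is thin.
The difference of two augmented morphisms takes values in the kernel of the augmentation, so uniqueness follows from Lemma~\ref{basic}(c).

(b) By the uniqueness in (a), $\Delta$ is coassociative and cocommutative, with counit $\eps$.
So each dual space $\cN_c^*$ is a commutative $\FF$-algebra with unit $\eps_c$, and the transposes of $\iota$ and $\tau$ are unital homomorphisms.
Since $|\FF|=2$, squaring is a linear map on $\cN_c^*$.
It fixes the unit and commutes with homomorphisms, so its transpose is an augmented endomorphism of $\cN$.
By (a) this endomorphism is the identity.
Thus $\cN_c^*$ is a finite Boolean ring, that is, a product of copies of $\FF$.
Its unital homomorphisms to $\FF$ are the elements of
\[
Y_c=\{y\in\cN_c:\Delta y=y\otimes y,\ \eps y=1\},
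\]
which is therefore a basis of $\cN_c$.
The injective maps $\iota$ and $\tau$ send $Y_e$ into $Y_{\iota e}$ and $Y_{\tau e}$, so these sets are the cells of a graph $Y$ over $B$.

(c) By (a) the morphism commutes with the diagonals.
The only vectors $y$ of $\FF[Y]$ with $\Delta y=y\otimes y$ and $\eps y=1$ are the cells of $Y$, so cells are sent to cells.
\end{proof}

For connected $X$ the following is the sheaf form of the closure theorem of Jaikin-Zapirain~\cite{J24}.
We need it also for disconnected graphs, and Lemma~\ref{recog} gives a short proof.

\begin{proposition}\label{closure}
Let $X$ be a graph over $R$, no component of which is a tree.
\begin{enumerate}
\item[(a)] There is a surjective map $X\to\widehat X$ of graphs over $R$ such that $\FF[\widehat X]$ is closed and $\beta(\cA_X)=\ex(X)-\ex(\widehat X)$.
\item[(b)] If $X$ is connected and represents $H$, then $\beta(\cA_X)=d(H)$. If moreover $\FF[X]$ is closed, then $H$ is strictly compressed.
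\end{enumerate}
\end{proposition}
\begin{proof}
(a) The sheaf $\cN=\FF[X]/\cA_X^+$ is dense and closed.
The composite $\FF[X]\to\FF[X]\otimes\FF[X]\to\cN\otimes\cN$ is augmented, so it sends the dense sheaf $\cA_X^+$ into the thin sheaf $\ker(\eps\otimes\eps)$.
It therefore vanishes on $\cA_X^+$ and factors through $\cN$.
By Lemma~\ref{recog}, $\cN=\FF[\widehat X]$ and the quotient map comes from a surjection $X\to\widehat X$.
Its kernel $\cA_X^+$ has excess $\beta(\cA_X)$.

(b) The graph $\widehat X$ represents a subgroup containing $H$, so $\beta(\cA_X)\le d(H)$.
Conversely, let $H<L$.
The image $Q$ of $X$ in the Schreier coset graph of $L$ represents a free factor of $L$.
The kernel $\cK$ of $\FF[X]\to\FF[Q]$ lies in $\cA_X$, and
\[
\ex(\cK)=\ex(X)-\ex(Q)\ge\rk(H)-\rk(L).
\]
Hence $\beta(\cA_X)\ge d(H)$.
If $\cA_X$ is thin and $\rk(L)\le\rk(H)$, then $\cK=0$.
So $H$ is a free factor of $L$, and $H=L$.
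\end{proof}

\section{Extremal sheaves}
\label{sec3}
We now show that the largest factor by which tensoring with a given sheaf can increase the maximum excess is attained on a graph whose sheaf is closed.
The choice of the extremal sheaf, and its descent from a cover, are modelled on the maximal destabilizing subbundle of Harder and Narasimhan~\cite{HN75}.

\begin{theorem}\label{extremal}
Let $\cM$ be a monic sheaf on $R$.
There are a number $\mu\ge0$ and a non-empty branched graph $Y$ over $R$, with $\FF[Y]$ closed and $\mu\ex(Y)\le\beta(\cM)$, such that the following hold.
\begin{enumerate}
\item[(a)] Every monic sheaf $\cL$ on $R$ satisfies
\begin{equation}\label{slope}
\beta(\cM\otimes\cL)\le\mu\,\beta(\cL),
\end{equation}
with equality for $\cL=\FF[Y]$.
\item[(b)] If $Y'$ is a branched graph over $R$ and equality holds for $\cL=\FF[Y']$, then there is a map $Y'\to Y$.
\end{enumerate}
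\end{theorem}
\begin{proof}
We first work on an arbitrary regular cover $B$ of $R$, and we keep the name $\cM$ for the pullback of $\cM$.
Put $\phi(\cL)=\beta(\cM\otimes\cL)$.
Then $\phi$ has the properties of $\beta$ listed in Lemma~\ref{basic}(a), and by Lemma~\ref{tensor} it vanishes whenever $\beta$ does.

Call an augmented sheaf \emph{reduced} if it is closed and strictly dense.
One example is $\one=\FF[B]$.
If $\cN\ne0$ is reduced then, since $\ker\eps$ is thin,
\begin{equation}\label{bounded}
1\le\ex(\cN)=\beta(\cN)\le\beta(\one),\qquad\phi(\cN)\le\phi(\one)=\beta(\cM).
\end{equation}
So the ratio $\phi(\cN)/\beta(\cN)$ takes finitely many values on non-zero reduced sheaves.
Let $\mu$ be the largest.
Call $\cN$ \emph{extremal} if it has the largest excess among the reduced sheaves with ratio $\mu$.
Fix an extremal sheaf $(\cN,\eps)$.

\medskip\noindent
\emph{Step 1. Inequality \eqref{slope} holds if there is a morphism $\cL\to\one^m$ with thin kernel.}

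We use induction on $m$.
For $m=0$ the sheaf $\cL$ is thin and $\phi(\cL)=0$.
Let $m>0$.
Replacing $\cL$ by $\cL^-$ changes neither $\beta$ nor $\phi$, so assume that $\cL$ is strictly dense.
Let $\lambda:\cL\to\one$ be the last coordinate and let $\cC=(\ker\lambda)^+$.
The induction hypothesis applies to the dense sheaf $\cC$, and $\cL/\cC$, augmented by $\lambda$, is reduced.
Hence
\[
\phi(\cL)\le\phi(\cC)+\phi(\cL/\cC)\le\mu\ex(\cC)+\mu\ex(\cL/\cC)=\mu\,\beta(\cL).
\]

\medskip\noindent
\emph{Step 2. Let $\cL$ be strictly dense with $\phi(\cL)=\mu\beta(\cL)$, and suppose that \eqref{slope} holds for all subsheaves of $\cL\oplus\cN$.
Then every morphism $\lambda:\cL\to\one$ equals $\eps f$ for a unique $f:\cL\to\cN$.}

Uniqueness is Lemma~\ref{recog}(a).
Augment $\cL\oplus\cN$ by $\lambda+\eps$, let $\cC=(\ker(\lambda+\eps))^+$, and put $\cN'=(\cL\oplus\cN)/\cC$.
Then $\cN'$ is reduced and
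\[
\phi(\cN')\ge\phi(\cL\oplus\cN)-\phi(\cC)\ge\mu\ex(\cL\oplus\cN)-\mu\ex(\cC)=\mu\ex(\cN').
\]
Since $\cN$ is extremal, $\ex(\cN')\le\ex(\cN)$.
The natural morphism $j:\cN\to\cN'$ is augmented, so its kernel is thin.
Its cokernel is strictly dense, and
\[
\ex(\operatorname{coker}j)-\ex(\ker j)=\ex(\cN')-\ex(\cN)\le0.
\]
So the kernel and the cokernel are both zero.
We take for $f$ the natural morphism $\cL\to\cN'$ followed by $j^{-1}$.

By Step 1, the hypotheses of Step 2 hold whenever $\cL$ is extremal.
So there are augmented morphisms in both directions between any two extremal sheaves.
By Lemma~\ref{recog}(a) they are unique and mutually inverse.

\medskip\noindent
\emph{Step 3. From now on let $\mu$ and $\cN$ refer to the base $R$.
For every regular cover $\pi:B\to R$, the largest ratio on $B$ is again $\mu$, and $\pi^*\cN$ is extremal.}

Let $D$ be the group of the cover, and let $\cN'$ be extremal on $B$, with ratio $\mu'$.
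The sheaf $\pi^*\cN$ is reduced with ratio $\mu$, so $\mu'\ge\mu$.
For $\gamma\in D$ the translate $\gamma^*\cN'$ is also extremal.
Hence there is a unique augmented isomorphism $\cN'\to\gamma^*\cN'$, which consists of maps $\cN'_c\to\cN'_{\gamma c}$.
By uniqueness these maps form an action of $D$.
As $D$ acts freely on cells, identifying the stalks along each orbit gives an augmented sheaf $\cN''$ on $R$ with $\pi^*\cN''\cong\cN'$.
By Lemma~\ref{basic}(d), $\cN''$ is reduced with ratio $\mu'$.
So $\mu'=\mu$ and $\ex(\cN'')\le\ex(\cN)$, which proves Step 3.

Every monic sheaf on $R$ embeds in some $\one^m$ after pulling back to a regular cover.
So Steps 1 and 3, with Lemma~\ref{basic}(d), prove \eqref{slope} for all monic sheaves.

\medskip\noindent
\emph{Step 4. There is an augmented morphism $\cN\to\cN\otimes\cN$.}

Embed $\cN$ in a local system $\cU$.
Let $\cU^*$ be the dual local system, whose maps are the inverse transposes of those of $\cU$.
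By Lemma~\ref{tensor}, $\cN\otimes\cU^*$ is strictly dense.
By Lemma~\ref{generic} there is a local system $\cV\supseteq\cN$ such that every morphism $\cN\otimes\cU^*\to\cV$ has its image in $\cN$.

We claim that the inclusion $\cN\to\cV$ equals $(\id\otimes\eps)\Delta$ for some $\Delta:\cN\to\cV\otimes\cN$.
Pull back to a regular cover on which $\cV$ becomes $\one^m$.
There $\pi^*\cN$ is extremal, so Step 2, applied to each of the $m$ coordinates, gives a unique such lift.
Being unique, the lift is invariant under the group of the cover, so it descends to $R$.

View $\Delta$ as a morphism $\cN\to\cV\otimes\cU$.
By contraction it gives a morphism $\cN\otimes\cU^*\to\cV$, whose image lies in $\cN$.
So the image of $\Delta$ lies in $(\cN\otimes\cU)\cap(\cV\otimes\cN)=\cN\otimes\cN$.
Finally, $(\id\otimes\eps)\Delta=\id$ implies $(\eps\otimes\eps)\Delta=\eps$.

\medskip
By Lemma~\ref{recog}(b) we have $\cN\cong\FF[Y]$, and $Y$ is branched by Lemma~\ref{graph}.
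This completes (a), and \eqref{bounded} gives $\mu\ex(Y)\le\beta(\cM)$.
For (b), all subsheaves of $\FF[Y']\oplus\cN$ are monic, so they satisfy \eqref{slope}.
Step 2 gives an augmented morphism $\FF[Y']\to\FF[Y]$, and Lemma~\ref{recog}(c) applies.
\end{proof}

Since $\ex(Y)\ge1$, we have $\mu\le\beta(\cM)$, which gives the following.

\begin{corollary}\label{submult}
If $\cM$ and $\cL$ are monic sheaves on $R$, then $\beta(\cM\otimes\cL)\le\beta(\cM)\beta(\cL)$.
\end{corollary}

\section{The degree of inertia}
\label{sec4}
Applied to the sheaves $\FF[X]$, Corollary~\ref{submult} is the strengthened Hanna Neumann inequality.
Applied to the sheaves $\cA_X$, it gives more.

\begin{theorem}\label{defect}
For all finitely generated $H,G<F$,
\[
\rr(H,G)\le\rr(G)+d(H)\,(1+d(G)).
\]
Consequently $\rr(H,G)\le(1+d(H))\,\rr(G)$.
\end{theorem}
\begin{proof}
We may assume that $H$ and $G$ are non-trivial.
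With $X=\Gamma(H)$ and $Y=\Gamma(G)$, the augmentations give exact sequences
\begin{gather*}
0\to\cA_X\otimes\FF[Y]\to\FF[X\times Y]\to\FF[Y],\\
0\to\cA_X\otimes\cA_Y\to\cA_X\otimes\FF[Y]\to\cA_X.
\end{gather*}
By Lemmas~\ref{basic}(a) and~\ref{graph}, $\rr(H,G)\le\rr(G)+\beta(\cA_X)+\beta(\cA_X\otimes\cA_Y)$.
Proposition~\ref{closure}(b) and Corollary~\ref{submult} now give the first inequality.
If $G$ is non-cyclic, then so is every subgroup containing it, and $1+d(G)\le\rr(G)$.
If $G$ is cyclic, then $\rr(H,G)=0$.
\end{proof}

\begin{theorem}\label{main}
Let $H<F_n$ be finitely generated and non-cyclic.
There is a non-cyclic strictly compressed subgroup $C$ such that
\[
\di(H)=\max_G\frac{\rr(H,G)}{\rr(G)}=\frac pq,\qquad\text{where }p=\rr(H,C),\quad q=\rr(C),
\]
and $G$ ranges over the finitely generated non-cyclic subgroups.
Moreover,
\[
1\le q\le p\le\min\bigl(\rr(H),\,q+d(H)\bigr),
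\]
and $\Gamma(C)$ has at most $n\,2^{|E(\Gamma(H))|}$ edges.
In particular, $\di(H)$ is rational and computable.
\end{theorem}
\begin{proof}
Let $X=\Gamma(H)$, and take $\mu$ and $Y$ from Theorem~\ref{extremal} for $\cM=\FF[X]$.
Then $\rr(H,G)\le\mu\,\rr(G)$ for all $G$, so $\di(H)\le\mu$.
Taking $G=H$ shows that $\mu\ge1$.

Equality holds in \eqref{slope} for $Y$, hence for each of its components.
Let $Y_0$ be a component, and let $C$ be a subgroup that it represents.
Then $q\ge1$ and $\mu=p/q$.
The sheaf $\FF[Y_0]\subseteq\FF[Y]$ is closed, so $C$ is strictly compressed by Proposition~\ref{closure}(b).
As $d(C)=0$, Theorem~\ref{defect} for the pairs $(H,C)$ and $(C,H)$ gives $p\le q+d(H)$ and $p\le\rr(H)$.

Next we bound the size of $Y$.
Let $Z$ be the union of the components of $X\times Y$ of positive excess, so that $\ex(Z)=\mu\ex(Y)$.
As in Ivanov~\cite{I18a}, we attach to each edge $e$ of $Y$ its fibre $T_e=\{f\in E(X):(f,e)\in Z\}$.
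It suffices to show that two edges $e,e'$ with the same label and with $T_e=T_{e'}$ are equal.

Take two copies $Y_1,Y_2$ of $Y$, and interchange the terminal vertices of $e$ in $Y_1$ and $e'$ in $Y_2$.
The result is a graph $Y'$ over $R$ with unchanged degrees.
In two copies of $Z$, make the same interchange between $(f,e)$ and $(f,e')$ for all $f\in T_e$.
This gives a subgraph of $X\times Y'$ of excess $2\ex(Z)=\mu\ex(Y')$.
Since $Y$ is branched, every component of $Y''=(Y_1-e)\sqcup(Y_2-e')$ contains a cycle, and hence a vertex whose degree in $Y'$ is at least 3.
So $Y'$ is branched, and Theorem~\ref{extremal}(b) gives a map $Y'\to Y$.
As $\FF[Y'']$ is dense, Lemma~\ref{recog}(a) shows that this map agrees on $Y''$ with the natural one.
It therefore sends the modified edge $e$ to an edge with the same label going from $\iota e$ to $\tau e'$.
Since $Y\to R$ is an immersion, that edge equals both $e$ and $e'$.
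This proves the bound, and so $\mu$ can be found by inspecting finitely many graphs.

It remains to prove that $\di(H)\ge p/q$.
Let $Z_0$ be the part of $Z$ that lies in $X\times Y_0$.
It has excess $p$, and so at most $p$ components.
If it is connected, then $\rr(H\cap G)=p$ for a conjugate $G$ of $C$ and we are done.
Otherwise each component has excess less than $p\le\ex(X)$, so none of them is a covering of $X$.
We pass to a cover of $Y_0$ over which the components are large, and then connect them at a small cost.

Fix $t\ge1$.
By residual finiteness there is a connected regular cover $\widetilde Y\to Y_0$, of some degree $N$, such that the fundamental group of each component of $Z_0$ has an image of order at least $t$ in the group of the cover.
The preimage of $Z_0$ in $X\times\widetilde Y$ has excess $Np$.
It consists of components $Z_1,\ldots,Z_r$ of $X\times\widetilde Y$, with $r\le Np/t$.
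Each $Z_j$ covers a component of $Z_0$, so it is not a covering of $X$ either.
Hence there are a vertex $(u_j,y_j)$ of $Z_j$ and a path $e_j$ of length one from $u_j$ in $X$ whose label cannot be read from $y_j$ in $\widetilde Y$.

We use two standard properties of a connected branched graph such as $X$.
The number of reduced paths of length $\ell$ with a given first step tends to infinity with $\ell$.
Also, any two non-trivial reduced paths $P,P'$ extend to a reduced path $PWP'$ with $W$ non-trivial.
So we can choose reduced paths $P_j,Q_j$ in $X$ that begin with $e_j$, all of one length and with $2r$ distinct labels.
For $j<r$ we then choose a non-trivial path $W_j$ such that $P_jW_jQ_{j+1}^{-1}$ is reduced.

Attach to $\widetilde Y$ at $y_j$ new paths with the labels of $P_j$ and $Q_j$, identifying the common initial segments of new paths that start at the same vertex.
By the choice of the $e_j$, the result is still a graph over $R$.
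It consists of $\widetilde Y$ and hanging trees with $2r$ distinct leaves.
For $j<r$, join the leaf of $P_j$ to the leaf of $Q_{j+1}$ by a new arc with the label of $W_j$.
We obtain a connected graph $Y^*$ over $R$ of excess $Nq+r-1$.
The path $P_jW_jQ_{j+1}^{-1}$ lifts to $X\times Y^*$ and joins $Z_j$ to $Z_{j+1}$.
So one component of $X\times Y^*$ contains all the $Z_j$, and its excess is at least $Np$.
For a suitable conjugate $G$ of the subgroup represented by $Y^*$ we get
\[
\frac{\rr(H\cap G)}{\rr(G)}\ge\frac{Np}{Nq+r-1}\ge\frac{p}{q+p/t}.
\]
Letting $t\to\infty$ completes the proof.
\end{proof}

\begin{remark}
On subgroups of a given rank, the degree of inertia thus takes only finitely many values, whatever the rank of $F$.
If $H$ is not inert, then $\di(H)\ge1+1/(\rk(H)-2)$.
\end{remark}

\section{Intersections and joins}
\label{sec5}
We now use Proposition~\ref{closure} for a disconnected graph.

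\begin{theorem}\label{join}
For all finitely generated $H,G<F$,
\[
\rk(H\cap G)+\rk(H\vee G)\le\rk(H)+\rk(G)+d(H)\,d(G).
\]
\end{theorem}
\begin{proof}
The claim is clear if $H\cap G$ is trivial or $H\vee G$ is cyclic, so we exclude these cases.
Replacing $F$ by $H\vee G$ does not increase the defects, so assume that $F=H\vee G$.
Let $X$ and $Y$ be based graphs over $R$ representing $H$ and $G$, and let $W=X\sqcup Y$.

The morphism $\FF[X\times Y]\to\FF[W]$ given on cells by $(x,y)\mapsto x+y$ has its image in $\cA_W$.
Its kernel is $(\FF[X]\otimes\cA_Y)\cap(\cA_X\otimes\FF[Y])=\cA_X\otimes\cA_Y$.
By Corollary~\ref{submult} and Proposition~\ref{closure},
\begin{equation}\label{joineq}
\rk(H\cap G)-1\le\beta(\FF[X\times Y])\le d(H)d(G)+\ex(W)-\ex(\widehat W).
\end{equation}

The component $Z$ of $X\times Y$ that contains the base vertex is not a tree, so $\FF[Z]$ is dense.
By Lemma~\ref{recog}(a), the maps $Z\to X\to\widehat W$ and $Z\to Y\to\widehat W$ coincide.
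So the base vertices of $X$ and $Y$ have the same image.
Hence $\widehat W$ is connected and represents a subgroup containing $H$ and $G$, which must be $F$.
Substituting $\ex(\widehat W)=\rk(F)-1$ and $\ex(W)=\rk(H)+\rk(G)-2$ in \eqref{joineq} gives the result.
\end{proof}

\begin{remark}
Equality occurs for every pair of defects $a,b\ge0$.
In $F_2$, let $H$ consist of the words whose exponent sum in $x_1$ is divisible by $a+1$, and $G$ of those whose exponent sum in $x_2$ is divisible by $b+1$.
By the Schreier index formula $d(H)=a$, $d(G)=b$, and both sides equal $ab+a+b+4$.
\end{remark}

The next theorem is the conjecture of Soroko~\cite{So20}.

\begin{theorem}\label{soroko}
Let $h,k,v,c$ be integers with $2\le h\le k$, $2\le v\le h+k$ and $c\ge0$, and put $i=h+k-v$.
There are subgroups $H,G<F$ with
\[
\rk(H)=h,\quad\rk(G)=k,\quad\rk(H\vee G)=v,\quad\rk(H\cap G)=c
\]
if and only if
\[
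c\le
\begin{cases}
0&\text{for }i=0,\\
\lfloor i^2/4\rfloor+1&\text{for }1\le i\le2(h-1),\\
(h-1)(i-h+1)+1&\text{for }i\ge2(h-1).
\end{cases}
\]
\end{theorem}
\begin{proof}
The existence of subgroups for all these values is \cite[Theorem~1.1]{So20}.
For the converse we may assume that $F=H\vee G$.
Let $a=d(H)$ and $b=d(G)$, and choose subgroups $H'>H$ and $G'>G$ of ranks $h-a$ and $k-b$.
They are compressed and generate $F$, so Theorem~\ref{join} gives
\[
\rk(H'\cap G')\le i-a-b.
\]
If $c=0$ there is nothing to prove.
If $c=1$, then $H'\cap G'\ne1$, so $i\ge1$ and the bound holds.
If $c\ge2$, then $H'\cap G'$ is non-cyclic, so $b\le i-2-a$.
Theorem~\ref{join} for $H$ and $G$ then gives
\[
c\le i+ab\le i+a(i-2-a)=1+t(i-t),\qquad t=a+1.
\]
We always have $t(i-t)\le\lfloor i^2/4\rfloor$.
Since $H'$ is non-cyclic, $t\le h-1$, so for $i\ge2(h-1)$ we have $t(i-t)\le(h-1)(i-h+1)$.
\end{proof}

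The question of Ivanov~\cite{I17} on the case of equality has a positive answer.

\begin{corollary}
If $\rr(H\cap G)=\rr(H)\,\rr(G)>0$, then $\rk(H\vee G)=2$.
\end{corollary}
\begin{proof}
Let $h,k\ge2$ be the ranks of $H$ and $G$.
The join is non-cyclic, and by Theorem~\ref{join} its rank is at most
$h+k+(h-2)(k-2)-(h-1)(k-1)-1=2$.
\end{proof}

\section{Example: echelon forms with higher steps}
\label{sec6}
Let $F_i=\langle x_1,\ldots,x_i\rangle$, with $F_0=1$.
The \emph{steps} of $H$ with respect to this ordered basis are the non-negative integers
\[
s_i=\rk(H\cap F_i)-\rk(H\cap F_{i-1}),\qquad i=1,\ldots,n.
\]
An echelon subgroup is one whose steps are all at most 1 for some ordered basis.
So the theorem of Rosenmann~\cite{R13} is contained in the case where the sum below vanishes.

\begin{theorem}\label{echelon}
If $H$ has steps $s_1,\ldots,s_n$, then for every finitely generated $G$
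\[
\rr(H,G)\le\Bigl(1+\sum_{i=1}^n\max(s_i-1,0)\Bigr)\,\rr(G).
\]
\end{theorem}
\begin{proof}
We adapt the proof in~\cite{R13} that echelon subgroups are compressed.
Let $H<L$.
If $s_i>0$, then $L$ contains an element of $F_i$ outside $F_{i-1}$, so $L\cap F_{i-1}$ is a proper free factor of $L\cap F_i$.
Hence $\rk(L)$ is at least the number of non-zero steps.
As $\rk(H)=\sum_is_i$, we get $d(H)\le\sum_i\max(s_i-1,0)$, and Theorem~\ref{defect} applies.
\end{proof}

\begin{example}\label{ex1}
The constant is best possible for every sequence of positive steps, even if only $\rr(H\cap G)$ is to be bounded.
Such a sequence necessarily has $s_1=1$.
Let $H_2<F_2$ have index $s_2$, let $H_i<F_2$ have rank $s_i$ for $i\ge3$, and put
\[
H=\langle H_2,\;x_3H_3x_3^{-1},\;\ldots,\;x_nH_nx_n^{-1}\rangle.
\]
A graph for $H$ is obtained from based graphs for the $H_i$ by adding, for each $i\ge3$, an $x_i$-edge from the base vertex for $H_2$ to the base vertex for $H_i$.
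This graph shows that $H$ has the given steps and that
$\rr(H,F_2)=\sum_{i\ge2}\rr(H_i)=1+\sum_i(s_i-1)$.
By Theorems~\ref{main} and~\ref{echelon}, $\di(H)=1+\sum_i(s_i-1)$.
\end{example}

\begin{example}
The supremum defining $\di(H)$ need not be attained.
Let
\[
H=\langle x_1,\;x_2,\;x_3x_1x_3^{-1},\;x_3x_2x_3^{-1}\rangle<F_3.
\]
This is Example~\ref{ex1} with steps $1,1,2$, so $\di(H)=\rr(H,F_2)=2$.
Let $Y$ be the graph of Theorem~\ref{extremal} for $\cM=\FF[\Gamma(H)]$.
Then $2\ex(Y)\le\rr(H)=3$, so $Y$ is a connected branched graph of excess 1.
By Theorem~\ref{extremal}(b) it contains the rose $\Gamma(F_2)$, so it equals that rose.

Suppose that $\rr(H\cap G)=2\,\rr(G)>0$.
By Theorem~\ref{extremal}(b) again, $\Gamma(G)$ maps to $Y$, so it has no $x_3$-edges.
Then $\Gamma(H)\times\Gamma(G)$ consists of two disjoint copies of $\Gamma(G)$.
This gives $\rr(H\cap G)\le\rr(G)$, a contradiction.
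\end{example}

\section{Open problems}
\label{sec7}
The results above leave the following questions.
\begin{itemize}
\item Can $\di(H)$ be computed in time polynomial in the size of $\Gamma(H)$? Can the subgroup $C$ of Theorem~\ref{main} be chosen of polynomial size?
\item For which subgroups $H$ is the supremum defining $\di(H)$ attained?
\item Do Theorems~\ref{main} and~\ref{join} have analogues in surface groups, where the Hanna Neumann inequality is known by~\cite{AJ22}?
\end{itemize}

\begin{thebibliography}{99}
\bibitem{A22} B.~Abdenbi, Generalized echelon subgroups, arXiv:2210.08651.
\bibitem{AJ22} Y.~Antol\'in and A.~Jaikin-Zapirain, The Hanna Neumann conjecture for surface groups, \emph{Compos. Math.} 158 (2022).
\bibitem{DV96} W.~Dicks and E.~Ventura, \emph{The group fixed by a family of injective endomorphisms of a free group}, Contemp. Math. 195, Amer. Math. Soc., 1996.
\bibitem{EPS24} D.~Ernst-West, D.~Puder and M.~Seidel, Word measures on $GL_n(q)$ and free group algebras, \emph{Algebra Number Theory} 18 (2024).
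\bibitem{F15} J.~Friedman, Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture, with an appendix by W.~Dicks, \emph{Mem. Amer. Math. Soc.} 233 (2015).
\bibitem{HN75} G.~Harder and M.~S.~Narasimhan, On the cohomology groups of moduli spaces of vector bundles on curves, \emph{Math. Ann.} 212 (1975).
\bibitem{I17} S.~V.~Ivanov, On a conjecture of Imrich and M\"uller, \emph{J. Group Theory} 20 (2017); arXiv:1607.04885.
\bibitem{I18a} S.~V.~Ivanov, The intersection of subgroups in free groups and linear programming, \emph{Math. Ann.} 370 (2018); arXiv:1607.08303.
\bibitem{I18b} S.~V.~Ivanov, On joins and intersections of subgroups in free groups, \emph{J. Comb. Algebra} 2 (2018), 1--18.
\bibitem{J17} A.~Jaikin-Zapirain, Approximation by subgroups of finite index and the Hanna Neumann conjecture, \emph{Duke Math. J.} 166 (2017).
\bibitem{J24} A.~Jaikin-Zapirain, Free groups are $L^2$-subgroup rigid, arXiv:2403.09515.
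\bibitem{K09} A.~Kent, Intersections and joins of free groups, \emph{Algebr. Geom. Topol.} 9 (2009), 305--325.
\bibitem{M12} I.~Mineyev, Submultiplicativity and the Hanna Neumann conjecture, \emph{Ann. of Math.} 175 (2012).
\bibitem{N90} W.~D.~Neumann, On intersections of finitely generated subgroups of free groups, in \emph{Groups, Canberra 1989}, Lecture Notes in Math. 1456, Springer, 1990.
\bibitem{R13} A.~Rosenmann, On the intersection of subgroups in free groups: echelon subgroups are inert, \emph{Groups Complex. Cryptol.} 5 (2013); arXiv:1412.6908.
\bibitem{RV21} M.~Roy and E.~Ventura, Degrees of compression and inertia for free-abelian times free groups, \emph{J. Algebra} 568 (2021); arXiv:1901.02922.
\bibitem{Sh26} Y.~Shomroni, Probabilistic Hanna Neumann conjectures, with an appendix joint with N.~Ta Shma, arXiv:2601.00053.
\bibitem{So20} I.~Soroko, Realizable ranks of joins and intersections of subgroups in free groups, \emph{Internat. J. Algebra Comput.} 30 (2020); arXiv:1901.04463.
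\bibitem{St83} J.~R.~Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983).
\end{thebibliography}

\end{document}
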